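\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\HH}{\mathcal H_{L^2}}
\newcommand{\MM}{\mathcal M}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[K\"ahler potentials and $L^2$ harmonic forms]
{K\"ahler potentials and $L^2$ harmonic forms on moduli spaces of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^N$ be a smooth affine variety with a K\"ahler potential which
dominates the square of its gradient and grows like a power of $\log|z|$. We
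show that the space of $L^2$ harmonic forms on $M$ is the image of compactly
supported cohomology in ordinary cohomology. The Hitchin metric is of this type.
As a consequence, the moduli space of stable Higgs bundles with fixed
determinant and coprime rank and degree, over a curve of genus at least two,
carries no nonzero $L^2$ harmonic form. This proves a conjecture of Hausel from
1998 and extends it to every rank.

\bigskip
\noindent{\sc Mathematics Subject Classification} (2020): 58A14, 53C26, 32Q15, 14H60

\smallskip
\noindent{\sc Keywords}: $L^2$ harmonic form, K\"ahler potential, Hitchin metric,
character variety.
\end{abstract}
\maketitle

\section{Introduction}

Complete K\"ahler manifolds with a global potential arise in complex analysis, as
closed submanifolds of $\C^N$, and in gauge theory, as hyperk\"ahler moduli
spaces. In both cases the potential is often easy to estimate, while the metric
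near infinity is very hard to describe. This suggests

\begin{problem}
When does the growth of a K\"ahler potential determine the $L^2$ harmonic forms?
\end{problem}

\begin{definition}
For a complete oriented Riemannian manifold $M$, let $\HH^k(M)$ be the space of
complex $k$-forms $u\in L^2$ with $du=0$ and $d^*u=0$. Let $H^k_!(M)$ be the
image of $H^k_c(M,\C)\to H^k(M,\C)$.
\end{definition}

Every class in $H^k_!(M)$ has a representative in $\HH^k(M)$ (cf.
\cite{Anderson}, \cite{SegalSelby}). The difficulty is to decide whether there
are any other $L^2$ harmonic forms.

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, and let $r\ge2$ and
$d$ be coprime integers. Throughout, $\MM$ denotes the moduli space of stable
Higgs bundles $(E,\Phi)$ on $\Sigma$ of rank $r$, with fixed determinant of
degree $d$ and ${\rm tr}\,\Phi=0$. It has complex dimension $(r^2-1)(2g-2)$ and
carries Hitchin's complete hyperk\"ahler metric \cite{Hitchin87}. By analogy with
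Sen's prediction for monopoles \cite{Sen}, Hausel \cite{Hausel} proposed the
following.

\begin{conjecture}[Hausel]
For $r=2$ there is no nonzero $L^2$ harmonic form on $\MM$.
\end{conjecture}

Hausel proved the topological counterpart $H^*_!(\MM)=0$, and Heinloth
\cite{Heinloth} proved it for the $PGL_r$ moduli spaces in every rank. On the
analytic side, Hitchin \cite{Hitchin00} showed that $L^2$ harmonic forms can
occur only in the middle degree, using an argument of Gromov \cite{Gromov} as
extended by Jost--Zuo \cite{JostZuo}. To our knowledge the middle degree has
remained open, even as regards finite dimensionality. Hodge theorems such as
those of Hausel--Hunsicker--Mazzeo \cite{HHM} and Kottke--Rochon
\cite{KottkeRochon} require a model for the metric on the whole end. The
asymptotics of the Hitchin metric obtained in \cite{MSWW}, \cite{Fredrickson}
hold away from the singular fibers of the Hitchin map.

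Our main result is

\begin{theorem}\label{th:Hitchin}
For all $g\ge 2$ and all coprime $r\ge2$ and $d$, we have $\HH^k(\MM)=\{0\}$ in
every degree $k$.
\end{theorem}

It is deduced from a general Hodge theorem. For a closed submanifold
$M\subset\C^N$, let $\rho$ be the restriction of $|z|$. We write $a\lesssim b$ if
$a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\begin{theorem}\label{th:affine}
Let $M\subset\C^N$ be a smooth affine-algebraic variety of dimension $n\ge1$, and
let $\omega=\ddb\mu$ be a K\"ahler form on $M$. Suppose that for some $C_0>0$ and
$p>0$
\begin{gather}
i\partial\mu\wedge\db\mu\le C_0\,\mu\,\omega,\label{eq:gradient}\\
\mu\asymp\left[\log(2+\rho^2)\right]^p.\label{eq:growth}
\end{gather}
Then $\omega$ is complete, $\HH^k(M)=\{0\}$ for $k\neq n$, and $u\mapsto[u]$ is an
isomorphism
$$
\HH^n(M)\cong H^n_!(M).
$$
\end{theorem}

\begin{remark}
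(1) The vanishing for $k\ne n$ is known (cf. \cite{JostZuo}, \cite{McNeal}). The
new assertion concerns $k=n$. No bound on curvature or injectivity radius is
assumed.

(2) Both hypotheses pass to smooth closed algebraic subvarieties of $M$.

(3) Condition \eqref{eq:growth} cannot be replaced by properness of $\mu$. The
Taub--NUT metric on $\C^2$ has a proper potential satisfying \eqref{eq:gradient}
(see the formula in \cite{LeBrun}), and it carries a nonzero $L^2$ harmonic
$2$-form (cf. \cite{Hitchin00}). This potential grows like $\rho^4$ along
$|z_1|=|z_2|$.
\end{remark}

\begin{example}
On any smooth affine variety, $\mu=[\log(2+\rho^2)]^p$ with $p>1$ satisfies
\eqref{eq:gradient} with $C_0=p/(p-1)$. We shall see that $\MM$, viewed as a
character variety, satisfies both hypotheses with $p=2$.
\end{example}

Our starting point is the method of Chen--Xiong \cite{ChenXiong}. They prove
finiteness theorems on submanifolds of $\C^N$ with no model at infinity, using
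only that the potential $\rho^2$ controls its own gradient. A Hardy-type
inequality obtained from the potential is played against a Caccioppoli-type
cut-off estimate, so that $L^2$ mass cannot escape to infinity. For forms, their
inequality comes from the operator $[\ddb\varphi,\Lambda]$, following
Donnelly--Fefferman \cite{DF}, and it requires the degree to be away from $n$.

We follow the same scheme in degree $n$, where this operator has no sign. We
close up large pieces of $M$ inside a fixed projective compactification, and
replace the Hardy inequality by a Poincar\'e inequality modulo harmonic forms. The
latter comes from an upper bound for $[\ddb\varphi,\Lambda]$ on eigenforms. For a
compact K\"ahler manifold $(X,\omega)$, let $\lambda(\omega)$ be the smallest
positive eigenvalue of $\Delta=dd^*+d^*d$ on forms of all degrees.

\begin{theorem}\label{th:gap}
If $\omega$ and $\omega+\ddb\varphi$ are K\"ahler forms on a compact complex
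manifold of dimension $n$, then
$$
\left|\frac1{\lambda(\omega+\ddb\varphi)}-\frac1{\lambda(\omega)}\right|
\le4n\,(\sup\varphi-\inf\varphi).
$$
\end{theorem}

For functions, uniform spectral bounds without curvature assumptions have been
derived from estimates on potentials by Guo--Phong--Song--Sturm \cite{GPSS}. The
idea of bounding $L^2$ cohomology through a family of auxiliary metrics with
uniform estimates appears in Ohsawa's work on isolated singularities
\cite{Ohsawa}.

Theorem \ref{th:affine} does not cover metrics of Taub--NUT type, and so it
leaves Sen's original conjecture untouched.

\begin{problem}
Is there a version of Theorem \ref{th:affine}, allowing contributions from
infinity, for potentials which grow polynomially in some directions and
logarithmically in others?
\end{problem}

\section{Preliminaries}

\subsection{A commutator estimate}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. We normalize
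norms so that $|e_j|=1$ when $\omega=i\sum e_j\wedge\bar e_j$. Let
$L=\omega\wedge\cdot$ and $\Lambda=L^*$. Both have operator norm at most $n$. Let
$E_\lambda$ be the $\lambda$-eigenspace of $\Delta$ on forms of all degrees. By
the K\"ahler identities, $E_\lambda$ is preserved by $L,\Lambda$ and by
$\partial,\db,\partial^*,\db^*$, and each of the last four operators has norm at
most $\sqrt{\lambda/2}$ on $E_\lambda$ (see \cite{Demailly}, Chapter VI).

\begin{lemma}\label{lm:commutator}
For real $\varphi\in C^\infty(X)$ and $v\in E_\lambda$ we have
$$
\left|([\Lambda,\ddb\varphi]v,v)\right|\le4n\lambda\sup|\varphi|\cdot\|v\|^2 .
$$
\end{lemma}

\begin{proof}
As in the Chern--Levine--Nirenberg inequality, we move both derivatives off
$\varphi$. The Leibniz rule gives
$$
\partial\db\varphi\wedge v=\partial\db(\varphi v)-\partial(\varphi\,\db v)
+\db(\varphi\,\partial v)-\varphi\,\db\partial v .
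$$
Hence for $v,w\in E_\lambda$,
$$
(\partial\db\varphi\wedge v,w)=(\varphi v,\db^*\partial^*w)
-(\varphi\,\db v,\partial^*w)+(\varphi\,\partial v,\db^*w)
-(\varphi\,\db\partial v,w),
$$
which has modulus at most $2\lambda\sup|\varphi|\,\|v\|\,\|w\|$. Apply this to
both terms of
\[
([\Lambda,\ddb\varphi]v,v)=(\ddb\varphi\wedge v,Lv)-(\ddb\varphi\wedge\Lambda v,v).
\qedhere
\]
\end{proof}

\subsection{Two facts from Hodge theory}

\begin{lemma}\label{lm:norm}
The $L^2$ norm of the harmonic representative of a class in $H^n(X,\C)$ depends
on $\omega$ only through the ray $\mathbb R_{>0}[\omega]$.
\end{lemma}

\begin{proof}
The Hodge and Lefschetz decompositions of cohomology depend only on $[\omega]$.
They are orthogonal, and the Hodge--Riemann relations express the squared norm on
each summand by cup products with powers of $[\omega]$. Finally, the $L^2$ norm of
an $n$-form is unchanged when $\omega$ is multiplied by a positive constant.
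\end{proof}

\begin{proposition}[Deligne \cite{Deligne}, Corollaire 8.2.8]\label{prop:Deligne}
Let $X$ be a projective manifold and $D=\bigcup D_j$ a simple normal crossing
divisor. The kernel of $H^k(X,\C)\to H^k(X\setminus D,\C)$ is the sum of the
images of the Gysin maps $H^{k-2}(D_j,\C)\to H^k(X,\C)$.
\end{proposition}

\section{Proof of Theorem \ref{th:gap}}

After adding a constant we may assume that
$2\sup|\varphi|=\sup\varphi-\inf\varphi$. For $0\le t\le1$ put
$\omega_t=\omega+t\,\ddb\varphi$, and let $(\cdot,\cdot)_t$ be the corresponding
$L^2$ inner product.

We first compute its derivative at $t=s$. At a given point choose a coframe with
$\omega_s=i\sum e_j\wedge\bar e_j$ and $\ddb\varphi=i\sum b_je_j\wedge\bar e_j$.
The forms $e_I\wedge\bar e_J$ are orthogonal for every $t$, and
$$
\frac d{dt}\Big|_{t=s}|e_I\wedge\bar e_J|_t^2\,dV_t
=\Big(\sum_{j=1}^nb_j-\sum_{j\in I}b_j-\sum_{j\in J}b_j\Big)dV_s .
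$$
The number in parentheses is the eigenvalue of $B:=[\Lambda_s,\ddb\varphi]$ on
$e_I\wedge\bar e_J$. Thus for every fixed form $v$,
\begin{equation}\label{eq:variation}
\frac d{dt}\Big|_{t=s}\|v\|_t^2=(Bv,v)_s .
\end{equation}

Let $Z$ be the space of smooth closed forms, which does not depend on $t$. By the
Hodge decomposition,
\begin{equation}\label{eq:G}
G(t):=\frac1{\lambda(\omega_t)}
=\sup_{dv\ne0}\ \inf_{\zeta\in Z}\frac{\|v+\zeta\|_t^2}{\|dv\|_t^2}.
\end{equation}
We have $|(v,w)_t-(v,w)_s|\le C|t-s|\,\|v\|_t\|w\|_t$, where $C$ may depend on
$\omega$ and $\varphi$. Hence $G$ is Lipschitz, and it is enough to bound $G'(s)$
at each $s\in(0,1)$ where it exists.

Put $\lambda=\lambda(\omega_s)$ and choose a coexact $v\in E_\lambda$ for
$\omega_s$, with $\|v\|_s=1$. Then $dv\in E_\lambda$, $\|dv\|_s^2=\lambda$, and
$(v,\zeta)_s=0$ for all $\zeta\in Z$. It follows that
$|(v,\zeta)_t|\lesssim|t-s|\,\|\zeta\|_t$, so that
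$$
\inf_{\zeta\in Z}\|v+\zeta\|_t^2=\|v\|_t^2+O(|t-s|^2).
$$
Set $R(t)=\|v\|_t^2/\|dv\|_t^2$. By \eqref{eq:G} we have
$G(t)\ge R(t)-O(|t-s|^2)$, while $G(s)=R(s)$. Therefore $G'(s)=R'(s)$, and
\eqref{eq:variation} gives
$$
G'(s)=\frac{(Bv,v)_s}{\lambda}-\frac{(B\,dv,dv)_s}{\lambda^2}.
$$
By Lemma \ref{lm:commutator}, each term has modulus at most $4n\sup|\varphi|$.
Integrating over $[0,1]$ proves the theorem. \qed

\section{Proof of Theorem \ref{th:affine}}

We may assume that $M$ is connected. Let $\overline M$ be its closure in
$\mathbb P^N$ and $H_\infty$ the hyperplane at infinity. By Hironaka's theorem,
blow-ups with centers over $H_\infty$ give a projective manifold
$\pi:X\to\overline M$ such that $D=X\setminus M=D_1\cup\dots\cup D_m$ is a simple
normal crossing divisor. There is a $\pi$-ample divisor supported on $D$. Adding
a large multiple of $\pi^*H_\infty$, we obtain an ample divisor $\sum a_jD_j$
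with integers $a_j\ge1$.

Let $s_j$ be the canonical section of $\mathcal O(D_j)$. For a Hermitian metric on
this bundle put $\ell_j=-\log|s_j|^2$, and let $\theta_j$ be the smooth form on
$X$ which equals $\ddb\ell_j$ off $D_j$. We choose the metrics so that
$\ell_j\ge1$ and $\omega_0:=\sum a_j\theta_j$ is a K\"ahler form. Set
$$
\tau=\sum a_j\ell_j .
$$
Then $\ddb\tau=\omega_0$ on $M$ and $\tau\ge\ell_j$. Up to a bounded function,
$\log(1+\rho^2)$ is the combination of the $\ell_j$ whose coefficients are the
multiplicities of $\pi^*H_\infty$, and these are positive. Hence
\eqref{eq:growth} reads
\begin{equation}\label{eq:tau}
\mu\asymp\tau^p .
\end{equation}

Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,2]$ and
$\chi=0$ on $[3,\infty)$. In this section all constants are independent of the
parameter $T\ge 1$.

\begin{lemma}\label{lm:cap}
There exist K\"ahler forms $\omega_T$ on $X$ with the following properties.
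\begin{enumerate}
\item $\omega_T=\omega$ on $\{\tau<T\}$.
\item The ray $\mathbb R_{>0}[\omega_T]$ is independent of $T$.
\item $1/\lambda(\omega_T)\lesssim T^p$.
\item For each closed $(n-2)$-form $a$ on $D_j$ there is a constant $C_a$ such
that, for all large $T$ and all smooth closed $n$-forms $v$ on $X$,
$$
\Big|\int_{D_j}v\wedge a\Big|^2
\le C_a\int_{\{\tau\ge T\}}|v|^2_{\omega_T}\,dV_{\omega_T}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth convex function $F$ on $\mathbb R$ with $F=0$ on $(-\infty,1]$,
$F''>0$ on $(1,4)$ and $F'=1$ on $[4,\infty)$. Put $t=\tau/T$ and
$$
\Psi_T=\chi(t)^2\mu+KT^pF(t),
$$
where $K>0$ is to be chosen. We have
$$
\ddb(\chi^2\mu)=\chi^2\omega+4\chi\chi'\,{\rm Re}(i\partial t\wedge\db\mu)
+\mu\left[(\chi^2)'\,\ddb t+(\chi^2)''\,i\partial t\wedge\db t\right].
$$
By the Schwarz inequality and \eqref{eq:gradient}, the middle term is at least
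$$
-\tfrac12\chi^2\omega-8C_0\mu(\chi')^2\,i\partial t\wedge\db t .
$$
Since $\ddb t>0$, it follows from \eqref{eq:tau} that
$$
\ddb(\chi^2\mu)\ge-CT^p\left(\ddb t+i\partial t\wedge\db t\right)
\quad\text{on }\{2\le t\le3\}.
$$
On the other hand $\ddb F(t)=F'\,\ddb t+F''\,i\partial t\wedge\db t$. This form is
semipositive, it is positive where $t>1$, and $F',F''$ have a positive lower bound
on $[2,3]$. So we can fix $K$, independent of $T$, such that $\ddb\Psi_T>0$ on
$M$. With $\kappa=KT^{p-1}$ we have $\ddb\Psi_T=\kappa\omega_0$ on $\{t\ge4\}$.
Thus $\ddb\Psi_T$ extends to a K\"ahler form on $X$.

Next we add forms concentrated near the $D_j$, which will give (4). Set
$$
w_j=TF(\ell_j/T-4),\qquad \sigma_j=\theta_j+\ddb(w_j-\ell_j).
$$
The function $w_j-\ell_j$ is constant near $D_j$. It is therefore smooth on $X$,
and $|w_j-\ell_j|\lesssim T$. Off $D_j$ we have
$$
\sigma_j=\ddb w_j=F'\theta_j+T^{-1}F''\,i\partial\ell_j\wedge\db\ell_j ,
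$$
with $F',F''$ evaluated at $\ell_j/T-4$. Both $w_j$ and $\sigma_j$ vanish where
$\ell_j\le5T$, in particular where $t\le5$. Fix $\varepsilon>0$ such that
$2m\varepsilon\theta_j\ge-\omega_0$ for all $j$. Since $0\le F'\le1$, we also have
$2m\varepsilon\sigma_j\ge-\omega_0$. Define
$$
\omega_T=\ddb\Psi_T+\kappa\varepsilon\sum_j\sigma_j,\qquad
\widetilde\omega_T=\omega_T/\kappa .
$$
On $\{t\ge4\}\cup D$,
$$
\widetilde\omega_T=\frac{\omega_0}2
+\sum_j\Big(\varepsilon\sigma_j+\frac{\omega_0}{2m}\Big),
$$
and every summand is semipositive. Hence $\omega_T$ is K\"ahler on $X$, it
satisfies (1), and
\begin{equation}\label{eq:domination}
\omega_0\le2\widetilde\omega_T,\qquad
-\widetilde\omega_T\le\varepsilon\sigma_j\le\widetilde\omega_T
\qquad\text{on }\{t\ge4\}\cup D.
\end{equation}

The form $\widehat\omega=\omega_0+\varepsilon\sum\theta_j$ is K\"ahler and does not
depend on $T$. We have $\widetilde\omega_T=\widehat\omega+\ddb\varphi_T$, where
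$$
\varphi_T=\kappa^{-1}\chi(t)^2\mu+T\,(F(t)-t)+\varepsilon\sum_j(w_j-\ell_j).
$$
This function is smooth on $X$, which proves (2). By \eqref{eq:tau} it satisfies
$|\varphi_T|\lesssim T$. Theorem \ref{th:gap} now gives
$1/\lambda(\widetilde\omega_T)\lesssim T$, so that
$1/\lambda(\omega_T)=\kappa/\lambda(\widetilde\omega_T)\lesssim T^p$. This is (3).

To prove (4), pull $a$ back by a smooth retraction to a closed form $\tilde a$ on
a fixed tubular neighborhood $U_j$ of $D_j$. For large $T$, the supports of $w_j$
and $\sigma_j$ lie in a fixed compact subset of $U_j$. The Poincar\'e--Lelong
formula gives $\ddb w_j=\sigma_j-2\pi[D_j]$ as currents. Since $v\wedge\tilde a$ is
closed on $U_j$,
$$
2\pi\int_{D_j}v\wedge a=\int_Xv\wedge\tilde a\wedge\sigma_j .
$$
By \eqref{eq:domination}, the pointwise norm of $\tilde a\wedge\sigma_j$ with
respect to $\widetilde\omega_T$ is bounded independently of $T$. The volume of
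$(X,\widetilde\omega_T)$ equals that of $(X,\widehat\omega)$. So the $n$-form
$\tilde a\wedge\sigma_j$ has bounded $L^2$ norm with respect to
$\widetilde\omega_T$, and its norm with respect to $\omega_T$ is the same. It
vanishes on $\{\tau<T\}$, and (4) follows from the Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:affine}]
The function $\sqrt\mu$ is proper and has bounded gradient, so $\omega$ is
complete. By \eqref{eq:tau} there is $b>0$ such that
$\{\mu\le3bT^p\}\subset\{\tau<T\}$ for all $T$. Put
$$
\eta_T=\chi\big(\mu/(bT^p)\big),\qquad S_T=\{2bT^p\le\mu\le3bT^p\}.
$$
Then $\eta_T$ has compact support in $\{\tau<T\}$, $d\eta_T$ is supported in $S_T$,
and \eqref{eq:gradient} gives
\begin{equation}\label{eq:cutoff}
|d\eta_T|^2\lesssim T^{-p}.
\end{equation}

\emph{Step 1: the known parts.} Let $u\in\HH^k(M)$ with $k<n$. The form $Lu$ is in
$L^2$ and $\Delta Lu=0$, so it is coclosed by completeness. Also
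$Lu=d(i\db\mu\wedge u)$. Since $|d\eta_T||\db\mu|\lesssim1$,
$$
\int_M\eta_T|Lu|^2=\left|(d\eta_T\wedge\db\mu\wedge u,Lu)\right|
\lesssim\int_{S_T}|u|^2\longrightarrow0 .
$$
As $L$ is injective in degree $k<n$, we get $u=0$. The Hodge star gives the case
$k>n$.

If $\beta$ is a closed $n$-form with compact support, Kodaira's decomposition gives
$\beta=u+\lim d\beta_\nu$ in $L^2$, with $u\in\HH^n(M)$ and $\beta_\nu$ smooth and
compactly supported. Then $\beta-u$ pairs to zero with all compactly supported
closed $n$-forms, so $[u]=[\beta]$ by Poincar\'e duality. Thus the image of
$\HH^n(M)$ in $H^n(M,\C)$ contains $H^n_!(M)$.

\emph{Step 2: transplanting a harmonic form to $X$.} Let $u\in\HH^n(M)$. We regard
$\eta_Tu$ as a form on $(X,\omega_T)$ and write $\|\cdot\|_T$ for the $L^2$ norm
there. By Lemma \ref{lm:cap}(1) and \eqref{eq:cutoff} we have the
Caccioppoli-type estimate
$$
\|d(\eta_Tu)\|_T^2+\|d^*(\eta_Tu)\|_T^2=\int_M|d\eta_T|^2|u|^2
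\lesssim T^{-p}\int_{S_T}|u|^2 .
$$
Let $u_T$ be the harmonic part of $\eta_Tu$ on $(X,\omega_T)$. The factor $T^{-p}$
cancels against Lemma \ref{lm:cap}(3), and we obtain
\begin{equation}\label{eq:key}
\|\eta_Tu-u_T\|_T^2\lesssim\int_{S_T}|u|^2\longrightarrow0\qquad(T\to\infty).
\end{equation}
Since $\|u_T\|_T\le\|u\|$, Lemma \ref{lm:cap}(2) and Lemma \ref{lm:norm} show that
the classes $[u_T]$ are bounded in $H^n(X,\C)$. Let $c$ be their limit along any
sequence $T\to\infty$ for which the limit exists. Let $V$ be the kernel of
$H^n(X,\C)\to H^n(M,\C)$, and $V^\perp$ its annihilator under the cup product. We
claim that
\begin{equation}\label{eq:claim}
c|_M=[u],\qquad c\in V^\perp .
\end{equation}
If $\beta$ is a closed $n$-form with compact support in $M$, then $\|\beta\|_T$ is
constant for large $T$, and \eqref{eq:key} gives
$\int_Xu_T\wedge\beta\to\int_Mu\wedge\beta$. This proves the first assertion. Since
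$\eta_Tu=0$ on $\{\tau\ge T\}$, Lemma \ref{lm:cap}(4) gives
$$
\Big|\int_{D_j}u_T\wedge a\Big|^2\le C_a\|\eta_Tu-u_T\|_T^2\longrightarrow0
$$
for every closed $(n-2)$-form $a$ on $D_j$. So $c$ annihilates the images of the
Gysin maps, and the second assertion follows from Proposition
\ref{prop:Deligne}.

\emph{Step 3: conclusion.} The map $H^n_c(M,\C)\to H^n(X,\C)$ is the transpose of
the restriction map, so its image is $V^\perp$. Hence \eqref{eq:claim} shows that
$[u]\in H^n_!(M)$.

It remains to prove injectivity. Suppose $[u]=0$, so that $c\in V$. Apply Step 2
to $u'=*\bar u\in\HH^n(M)$. Along a subsequence of the same sequence we get a
limit class $c'\in V^\perp$. By \eqref{eq:key} for $u$ and $u'$,
$$
0=\int_Xc\cup c'=\lim\int_Xu_T\wedge u'_T=\lim\int_M\eta_T^2\,u\wedge*\bar u=\|u\|^2 .
$$
Thus $u=0$.
\end{proof}

\section{Proof of Theorem \ref{th:Hitchin}}

\subsection{The potential of the Hitchin metric}
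The space $\MM$ is the quotient by unitary gauge transformations of the space of
solutions $(\nabla,\Phi)$ of Hitchin's equations, and its metric is the quotient
of the $L^2$ metric. Let $I,J,K$ be the complex structures, $I$ being that of
Higgs bundles. We use the following standard facts, due to Hitchin
\cite{Hitchin87}, Donaldson \cite{Donaldson}, Corlette \cite{Corlette} and Simpson
\cite{Simpson} (see also \cite{HT}).

\begin{enumerate}
\item[(H1)] The holonomy of $\nabla+\Phi+\Phi^*$ identifies $(\MM,J)$
biholomorphically with the smooth affine variety
$$
\MM_B=\Big\{A\in SL_r(\C)^{2g}:\
\prod_{j=1}^g[A_{2j-1},A_{2j}]=\epsilon\cdot{\rm Id}\Big\}/\!/SL_r(\C),
$$
where $\epsilon$ is a primitive $r$-th root of unity determined by $d$.

\item[(H2)] The circle action $\Phi\mapsto e^{i\vartheta}\Phi$ is isometric, has a
constant multiple of $\|\Phi\|_{L^2}^2$ as moment map for $\omega_I$, and rotates
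$\omega_J+i\omega_K$. Consequently $c_0\|\Phi\|_{L^2}^2$ is a K\"ahler potential for
$(\MM,J,\omega_J)$, for some $c_0>0$ (cf. \cite{HKLR} and \cite{Hitchin87},
\S\,9).

\item[(H3)] Write $\Sigma=\mathbb D/\pi_1$, and let $\varrho:\pi_1\to PSL_r(\C)$
send the standard generators $\gamma_j$ to $A_j$. Let $P=SL_r(\C)/SU(r)$. The
solution $(\nabla,\Phi)$ defines a $\varrho$-equivariant harmonic map
$f:\mathbb D\to P$, whose energy $\mathcal E$ over $\Sigma$ is a fixed positive
multiple of $\|\Phi\|_{L^2}^2$. Since $P$ has nonpositive curvature, $f$ minimizes
energy among equivariant locally Lipschitz maps.
\end{enumerate}

We regard $P$ as the space of positive Hermitian matrices of determinant one, with
the action $h\cdot Q=hQh^*$. The distance $d_P(Q,Q')$ is the Euclidean norm of the
vector of logarithms of the eigenvalues of $Q^{-1}Q'$.

Let $z_1,\dots,z_N$ be homogeneous generators, of positive degrees $k_j$, of the
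algebra of conjugation invariant polynomials in $2g$ matrices of size $r$. They
embed $\MM_B$ as a closed subvariety of $\C^N$. Using the Hilbert--Schmidt norm
on tuples of matrices, put
$$
\nu(A)=\inf_{h\in SL_r(\C)}\|hAh^{-1}\| .
$$
On $\MM_B$ we have $\nu\ge\sqrt{2gr}$, so $\log\nu\ge1$. The next two lemmas are of
a well-known kind (compare \cite{KempfNess} and \cite{DDW}). We prove them in the
form that we need.

\begin{lemma}\label{lm:invariants}
On $\MM_B$ we have $\log\nu\asymp\log(2+\rho^2)$.
\end{lemma}

\begin{proof}
By invariance and homogeneity, $|z_j|\lesssim\nu^{k_j}$. Conversely, call a tuple
$A'$ minimal if $\|hA'h^{-1}\|\ge\|A'\|$ for all $h$. The minimal tuples of norm
one form a compact set. The orbit closure of such a tuple does not contain $0$, and
invariants separate disjoint closed invariant subvarieties. So the $z_j$ have no
common zero on this compact set. By homogeneity,
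$\|A'\|\lesssim\max_j|z_j(A')|^{1/k_j}$ for all minimal $A'$. The orbit closure of
any $A$ contains a minimal tuple of norm $\nu(A)$, which has the same invariants
as $A$. Hence $\nu\lesssim\max_j|z_j|^{1/k_j}$.
\end{proof}

\begin{lemma}\label{lm:energy}
On $\MM_B$ we have $1+\sqrt{\mathcal E}\asymp\log\nu$.
\end{lemma}

\begin{proof}
Fix Euclidean discs $B_0\subset B\Subset\mathbb D$ with $\gamma_jB_0\subset B$ for all
$j$. Integrating $|df|$ along line segments gives the usual Poincar\'e inequality
$$
\int_B\int_Bd_P(f(x),f(y))\,dx\,dy\lesssim\int_B|df|\lesssim\sqrt{\mathcal E},
$$
where the last step uses that finitely many fundamental domains cover $B$. So there
is a point $Q=f(y)$ with $\int_Bd_P(f(x),Q)\,dx\lesssim\sqrt{\mathcal E}$. By
equivariance,
$$
d_P(Q,A_j\cdot Q)\le d_P(Q,f(\gamma_jx))+d_P(f(x),Q).
$$
Averaging over $x\in B_0$ yields $d_P(Q,A_j\cdot Q)\lesssim\sqrt{\mathcal E}$. Write
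$Q=hh^*$ with $h\in SL_r(\C)$. Then $2\log\|h^{-1}A_jh\|_{\rm op}\le d_P(Q,A_j\cdot Q)$,
and therefore $\log\nu\lesssim1+\sqrt{\mathcal E}$.

For the converse, conjugate $A$ so that $\|A\|\le2\nu$. Since $\det A_j=1$, we have
$\|A_j^{\pm1}\|_{\rm op}\le(2\nu)^r$. Hence
$\|\varrho(\gamma)\|_{\rm op}\le(2\nu)^{r|\gamma|}$, where $|\gamma|$ is the word
length and $\varrho(\gamma)$ is lifted to $SL_r(\C)$ in any way. Let $\delta$ be the
hyperbolic distance on $\mathbb D$. As $\Sigma$ is compact,
$|\gamma|\lesssim1+\delta(0,\gamma0)$, and the number of $\gamma$ with
$\delta(0,\gamma0)\le R$ grows at most exponentially in $R$. So for $s=C\log\nu$,
with $C$ large and independent of $A$, the series
$$
Q(x)=\sum_{\gamma\in\pi_1}e^{-s\,\delta(x,\gamma0)}\varrho(\gamma)\varrho(\gamma)^*
$$
converges to a positive Hermitian matrix. It satisfies
$Q(\gamma x)=\varrho(\gamma)Q(x)\varrho(\gamma)^*$ and, by the triangle inequality,
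$$
e^{-s\,\delta(x,y)}Q(y)\le Q(x)\le e^{s\,\delta(x,y)}Q(y).
$$
Thus $(\det Q)^{-1/r}Q$ is an equivariant map to $P$ with Lipschitz constant at
most $\sqrt r\,s$. By (H3), $\mathcal E\lesssim s^2\lesssim(\log\nu)^2$.
\end{proof}

\begin{proposition}\label{prop:Hodge}
We have $\HH^k(\MM)\cong H^k_!(\MM)$ for all $k$.
\end{proposition}

\begin{proof}
By (H2), $\mu=c_0(1+\|\Phi\|_{L^2}^2)$ is a K\"ahler potential on $\MM_B$. Lemmas
\ref{lm:invariants} and \ref{lm:energy} give \eqref{eq:growth} with $p=2$. By the
moment map property, $|d\mu|$ is a constant multiple of the length of the vector
field generating the circle action. This field is the image in the quotient of
the tangent vector $(0,i\Phi)$, and passing to the quotient does not increase
length. Hence $|d\mu|^2\lesssim\|\Phi\|_{L^2}^2\lesssim\mu$, which is
\eqref{eq:gradient}. So Theorem \ref{th:affine} applies. Outside the middle degree
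both sides vanish, since every class in $H^k_!$ has an $L^2$ harmonic
representative.
\end{proof}

\subsection{The topological input}
For $r=2$, Hausel's theorem \cite{Hausel} states that $H^*_!(\MM)=0$. Together with
Proposition \ref{prop:Hodge}, this already proves his conjecture.

For general $r$ we combine two published results. The group
$\Gamma={\rm Pic}^0(\Sigma)[r]$ acts on $\MM$ by tensor product and preserves the
fibers of the Hitchin map ${\sf h}:\MM\to\mathbb A$, which is proper.

\begin{enumerate}
\item[(T1)] (Heinloth \cite{Heinloth}.) The map
$H^*_c(\MM/\Gamma,\C)\to H^*(\MM/\Gamma,\C)$ is zero.

\item[(T2)] (Maulik--Shen \cite{MaulikShen}.) Let $\xi$ be a character of $\Gamma$,
let $\mathcal L\in\Gamma$ correspond to $\xi$ under the Weil pairing, and let
$\MM^{\mathcal L}$ be its fixed locus. The $\xi$-isotypic part of $R{\sf h}_*\C$ is
isomorphic to a shift of a direct summand of $R({\sf h}|_{\MM^{\mathcal L}})_*\C$.
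\end{enumerate}

The following consequence is routine, and we do not claim it as new.

\begin{lemma}\label{lm:topology}
$H^*_!(\MM)=0$.
\end{lemma}

\begin{proof}
By (T1), the $\Gamma$-invariant part vanishes. Let $\xi\neq1$ and let
$\iota:\{0\}\to\mathbb A$ be the inclusion. Because the $\C^*$-action contracts
$\mathbb A$ to $0$, the restriction $H^*(\MM)\to H^*({\sf h}^{-1}(0))$ is an
isomorphism. Dually, so is $H^*_{{\sf h}^{-1}(0)}(\MM)\to H^*_c(\MM)$. Thus
$H^*_c(\MM)\to H^*(\MM)$ is the map induced by
$\iota^!R{\sf h}_*\C\to\iota^*R{\sf h}_*\C$.

By the decomposition theorem \cite{BBD}, $R{\sf h}_*\C$ is a direct sum of shifts of
simple perverse sheaves $\mathcal P$. If the support of $\mathcal P$ is not a point,
then $\iota^!\mathcal P$ has cohomology only in positive degrees and
$\iota^*\mathcal P$ only in negative degrees, so $\mathcal P$ contributes nothing.
By (T2), it suffices to show that $R({\sf h}|_{\MM^{\mathcal L}})_*\C$ has no summand
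supported at a point.

Let $e>1$ be the order of $\mathcal L$ and $\varpi:\Sigma'\to\Sigma$ the associated
unramified cyclic cover. Let $\MM'$ be the smooth moduli space of stable Higgs
bundles $(E',\Phi')$ of rank $r/e$ on $\Sigma'$ whose direct image has the
prescribed determinant and trace zero. Direct image identifies
$\MM'/(\mathbb Z/e)$ with $\MM^{\mathcal L}$ (\cite{HT}, \S\,7). The induced map
$\MM'\to\mathbb A$ is the composite of the proper Hitchin map
${\sf h}':\MM'\to\mathbb A'$ and the finite map $q:\mathbb A'\to\mathbb A$ given by
the norm of characteristic polynomials. So $R({\sf h}|_{\MM^{\mathcal L}})_*\C$ is a
direct summand of $q_*R{\sf h}'_*\C$.

The holomorphic $1$-forms $\alpha$ on $\Sigma'$ with ${\rm tr}_\varpi\alpha=0$ form a
vector space of dimension $(e-1)(g-1)>0$. It acts on $\MM'$ by
$\Phi'\mapsto\Phi'+\alpha\cdot{\rm Id}$, and it acts compatibly and freely on
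$\mathbb A'$. The finitely many supports of the simple summands of $R{\sf h}'_*\C$
are invariant under this connected group, so none of them is a point. The finite
map $q$ takes intersection complexes to intersection complexes with supports of
the same dimension, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Hitchin}]
Combine Proposition \ref{prop:Hodge} with Lemma \ref{lm:topology}.
\end{proof}

\end{document}
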